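\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\partial}
\newcommand{\mc}{\mathcal}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Spectral rigidity of dispersing billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that dispersing (Sinai) billiards with finite horizon are length spectrally rigid: a smooth deformation of the scatterers and of the flat torus which preserves the lengths of the periodic orbits is a rigid motion. This holds in every dimension, with no assumption of symmetry, analyticity or genericity. More generally, we find the kernel of the X-ray transform over periodic billiard orbits on tensor fields of any order. The proof combines a Pestov identity for individual Fourier modes, which forces solutions of the transport equation to have finite degree, with a regularity theorem for these solutions in the presence of grazing trajectories.
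\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec_intro}

A closed manifold of negative curvature cannot be deformed without changing the lengths of its closed geodesics. This was proved by Guillemin and Kazhdan \cite{GK} for surfaces and by Croke and Sharafutdinov \cite{CS} in general. The proofs have two steps. The Liv\v{s}ic theorem \cite{L,dLMM} turns the linearized problem into a transport equation with a smooth solution, and an energy identity shows that this solution is a polynomial in the velocity.

Dispersing billiards \cite{S} are the counterpart of negative curvature among billiards, and it is natural to ask whether they are rigid in the same sense. The difficulty comes from trajectories that graze the boundary. The flow is not differentiable along them, they are dense, and they cut the stable and unstable manifolds into arbitrarily small pieces. Thus the smooth Liv\v{s}ic theorem is not available.

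The purpose of this paper is to prove rigidity for these systems. We follow the scheme by which Guillarmou, Paternain, Salo and Uhlmann \cite{GPSU} treated transport equations with a connection in the presence of trapping. There, regularity is obtained by playing the two directions of time against each other, and finite degree is obtained by iterating the Pestov identity on single Fourier modes. In our setting the curvature is concentrated on the boundary, and the microlocal part of their argument has to be replaced by an argument with functions of bounded variation.

\subsection{Main results}

Let $d\geq2$ and let $\Lambda\subset\R^d$ be a lattice. A \emph{scatterer} is a compact convex body whose boundary is smooth and has positive definite second fundamental form. Consider a $\Lambda$-invariant family of pairwise disjoint scatterers, finite modulo $\Lambda$. Let $\tQ$ be the complement in $\R^d$ of their interiors. We call $Q=\tQ/\Lambda$ a \emph{dispersing table}. It has \emph{finite horizon} if every straight line meets the interior of some scatterer.

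Write $SQ=Q\times S^{d-1}$. For $q\in\pl Q$ let $n(q)$ be the unit normal pointing out of the scatterer, and let $R_qv=v-2\ip{v}{n(q)}n(q)$. The billiard flow $\varphi_t$ is generated by $X=v\cdot\nabla_x$ in the interior, and replaces $(q,v)$ by $(q,R_qv)$ at the boundary. A trajectory is \emph{regular} if it is never tangent to $\pl Q$.

\vspace{12pt}

\noindent{\bf Length spectrum.}
The \emph{length spectrum} $\mc L(Q)$ is the set of lengths of the regular periodic orbits. A \emph{deformation} of $Q$ is a family of dispersing tables $Q_s=\Psi_s(\tQ)/A_s\Lambda$, with $s$ in an interval containing $0$. Here $\Psi_s$ is a smooth family of diffeomorphisms of $\R^d$ with $\Psi_0=\mathrm{Id}$, and $\Psi_s(x+k)=\Psi_s(x)+A_sk$ for all $k\in\Lambda$ and some $A_s\in GL(d,\R)$. Thus the shapes and positions of the scatterers may vary, and so may the torus.

\begin{Theorem}\label{thm_rigidity}
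Let $Q_s$ be a deformation through dispersing tables with finite horizon, in any dimension $d\geq2$. If $\mc L(Q_s)$ does not depend on $s$, then there is a smooth family of Euclidean isometries $g_s$, with linear part $A_s$, such that $\tQ_s=g_s(\tQ_0)$.
\end{Theorem}

The proof only uses that $\bigcup_s\mc L(Q_s)$ has empty interior. Earlier results on length spectral rigidity of billiards concern planar tables. They include the following:
\begin{itemize}
\item deformations of axially symmetric convex domains close to a disc \cite{DKW};
\item curvatures at period two orbits, and Lyapunov exponents, of open dispersing billiards \cite{BDKL};
\item analytic open dispersing billiards with symmetries, under a genericity condition \cite{DKL};
\item piecewise analytic Bunimovich billiards \cite{CKZ};
\item Sinai billiards with finite horizon, which are determined by an \emph{enriched} marked length spectrum \cite{FL}.
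\end{itemize}
The last result, due to Finamore and Leguil, is the closest to ours. It is global, but its data also include lengths of closed curves which run along the scatterers and are not billiard orbits. Theorem \ref{thm_rigidity} concerns deformations only, and uses nothing but genuine periodic orbits. To our knowledge it is new for $d=2$, and no rigidity theorem was known for dispersing tables with $d\geq3$.

\vspace{12pt}

\noindent{\bf X-ray transform.}
For a real function $f\in C^\infty(SQ)$ and a regular periodic orbit $\gamma$ put $If(\gamma)=\int_\gamma f\,dt$. Expanding in spherical harmonics in $v$, we write $f=\sum_{k\geq0}f_k$. As in \cite{GPSU}, $f$ has \emph{degree $m$} if $f_k=0$ for $k>m$. Symmetric $m$-tensor fields give functions of degree $m$. A function $u$ on $SQ$ is \emph{reflection invariant} if $u(q,R_qv)=u(q,v)$ for almost every $(q,v)\in\pl Q\times S^{d-1}$.

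\begin{Theorem}\label{thm_xray}
Let $Q$ be a dispersing table with finite horizon and let $f\in C^\infty(SQ)$ have degree $m$. Then $If=0$ if and only if $f=Xu$ for a reflection invariant Lipschitz function $u$ of degree $\max\{m-1,0\}$.
\end{Theorem}

In particular $I$ is injective on $C^\infty(Q)$. Theorem \ref{thm_rigidity} follows from the case $m=2$. For rays joining points of an outer boundary and reflecting on a \emph{single} convex obstacle, results of this type are due to Ilmavirta and Salo \cite{IS} and to Ilmavirta and Paternain \cite{IP}.

\vspace{12pt}

\noindent{\bf Transport equation.}
Let $\mc W$ be the space of $u\in L^\infty(SQ)$ with $\nabla_xu\in L^\infty(SQ)$. For such $u$ the function $u(\,\cdot\,,v)$ is Lipschitz on $Q$ for almost every $v$, so $u$ has boundary values. Most of our work goes into the following Liv\v{s}ic theorem.

\begin{Theorem}\label{thm_livsic}
Let $Q$ be a dispersing table with finite horizon. If $f\in C^\infty(SQ)$ and $If=0$, then there is a reflection invariant $u\in\mc W$ with $Xu=f$.
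\end{Theorem}

We first construct a measurable solution $u$, which is Lipschitz at scale $\eps$ outside a set of measure $O(\eps)$. The functions $w=e^{i\beta u}$ are then of bounded variation, and they solve the transport equation $(X-i\beta f)w=0$, whose potential is skew-Hermitian. Hence the singular part of $Dw$ is carried along by the flow, up to a phase. We show that it also passes unchanged through grazing collisions, and a monotonicity argument then removes it. Neither ergodicity nor any structure theory for the singular set is used. This matters when $d\geq3$, where that set is known to be badly behaved \cite{BCST}.

Several ingredients come from earlier work. The iteration in Section \ref{sec_degree} is that of \cite[Section 4]{GPSU}, and goes back to \cite{GK,PSU}. The boundary term in the Pestov identity was found in \cite{IS,IP}. Lemma \ref{lem_measure} is the classical estimate behind the size of stable manifolds \cite{SC}, and the infimum in Proposition \ref{prop_measurable} is a version of Ma\~n\'e's action potential. The monotone quadratic form of Section \ref{sec_prelim} is that of Wojtkowski \cite{W}. Chernov and Sim\'anyi \cite{ChS} applied it to the normals of smooth invariant hypersurfaces.

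\vspace{12pt}

\noindent{\bf Open questions.}
The following problems are not settled here.
\begin{itemize}
\item Does the marked length spectrum determine a dispersing table when $d\geq3$?
\item Does Theorem \ref{thm_rigidity} hold for tables with infinite horizon?
\item Does it hold with the Laplace spectrum in place of $\mc L(Q)$?
\end{itemize}

\vspace{12pt}

\noindent{\bf Structure of the paper.}
Section \ref{sec_prelim} collects facts on reflections. Section \ref{sec_pestov} contains the Pestov identity, and Section \ref{sec_degree} the finite degree theorem. Section \ref{sec_measurable} produces a measurable solution of the transport equation. Its regularity is studied in Section \ref{sec_regularity}, where Theorems \ref{thm_livsic} and \ref{thm_xray} are proved. Section \ref{sec_deformations} proves Theorem \ref{thm_rigidity}.

\section{Lines and reflections}\label{sec_prelim}

From now on $Q$ is a dispersing table with finite horizon. The letters $c,C$ denote positive constants depending only on $Q$, and on $f$ when $f$ is present. We extend $f$ to a smooth $\Lambda$-periodic function on $\R^d\times S^{d-1}$.

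\vspace{12pt}

\noindent{\bf The table.}
Fix $\rho>0$ such that distinct scatterers are more than $10\rho$ apart. We write $\varrho_O(x)=\dist(x,O)$ and $\varrho=\min_O\varrho_O$. Each $\varrho_O$ is convex. Both $\tQ$ and $Q$ are connected, and positivity of the second fundamental form gives
\begin{equation}\label{eq_convex}
\ip{n(q)}{q'-q}\leq-c|q'-q|^2,\qquad q\in\pl O,\ q'\in O.
\end{equation}
By finite horizon and compactness, there is $L$ such that every segment of length $L$ contains a point at depth at least $c$ inside a scatterer. A polygonal line in $\tQ$ therefore cannot be nearly straight over a length $L$. Thus there are $k_0$ and $c$ with the following property:
\begin{equation}\label{eq_turn}
\parbox{0.82\textwidth}{if a polygonal line in $\tQ$ has edges of length at least $10\rho$, then its direction changes by at least $c$ at one of any $k_0$ consecutive vertices.}
\end{equation}
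The Liouville measure $dx\,dv$ is invariant under $\varphi_t$, and almost every trajectory is regular.

\vspace{12pt}

\noindent{\bf The space of lines.}
Oriented lines $\ell=\{y+tv\}$, $y\perp v$, form a manifold with measure $d\ell=dy\,dv$, and $dx\,dv=d\ell\,dt$. After choosing a point $x\in\ell$, a tangent vector at $\ell$ is a pair $(\delta x,\delta v)\in v^\perp\times v^\perp$, consisting of a translation and a rotation about $x$. A complex covector $\xi$ is then a dual pair $(a,b)$. We put
\[
B(\xi,x)=-\operatorname{Re}\ip{a}{\bar b}.
\]
Replacing $x$ by $x+tv$ changes $(a,b)$ into $(a,b-ta)$, so
\begin{equation}\label{eq_Bfree}
B(\xi,x+tv)=B(\xi,x)+t|a|^2.
\end{equation}

Fix a scatterer $O$. Reflection at the entry point $q$ defines a diffeomorphism $\mc R$ of the set of lines meeting the interior of $O$, and $\mc R$ preserves $d\ell$. With $q$ as the base point on both lines, its differential is
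\[
(\delta x,\delta v)\mapsto\big(R_q\delta x,\ R_q(\delta v+\Theta\,\delta x)\big),
\]
where $\Theta$ is symmetric and positive definite; see \cite{SC}. It carries a covector $\xi^-=(a,b)$ to $\xi^+=(R_q(a-\Theta b),R_qb)$. Hence
\begin{equation}\label{eq_Brefl}
B(\xi^+,q)=B(\xi^-,q)+\ip{\Theta b}{\bar b}\geq B(\xi^-,q).
\end{equation}

\vspace{12pt}

\noindent{\bf Grazing lines.}
Let $p(\ell)$ be the minimum on $\ell$ of the signed distance to $\pl O$, taken negative inside $O$. The set $\Gamma=\{p=0\}$ of tangent lines is a compact smooth hypersurface, near which $p$ is smooth with $dp\neq0$. Suppose that $\ell$ crosses $\pl O$ at $q$ with direction $v$, and that $\ip{v}{n(q)}$ is small. A second order expansion of the signed distance along $\ell$ gives
\[
p(\ell)=-(1+o(1))\,\frac{\ip{v}{n(q)}^2}{2\,\mathrm{II}_q(v_T,v_T)},
\]
where $v_T$ is the tangential part of $v$. The quotient is unchanged when $v$ is replaced by $R_qv$. Therefore, uniformly as $p(\ell)\uparrow0$,
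\begin{equation}\label{eq_graze}
\dist(\mc R^{\pm1}\ell,\ell)\to0,\qquad p(\mc R^{\pm1}\ell)/p(\ell)\to1.
\end{equation}

\section{Pestov identity with reflections}\label{sec_pestov}

Let $H_k$ be the space of real spherical harmonics of degree $k$, and let $\Omega_k$ be the space of Lipschitz maps $Q\to H_k$. On $\Omega_k$ we have $X=X_++X_-$, where $X_\pm u$ takes values in $H_{k\pm1}$. Norms are $L^2$ norms, with the probability measure on $S^{d-1}$.

At a point of $\pl Q$ let $e_1,\dots,e_{d-1}$ be orthonormal principal directions, so that $\pl_{e_a}n=\kappa_ae_a$ with $\kappa_a>0$. In the frame $(e_1,\dots,e_{d-1},n)$ let
\[
L_a=v_a\pl_{v_n}-v_n\pl_{v_a}.
\]
The next identity is the analogue of \cite[Proposition 3.5]{GPSU}; compare also \cite{IP}. We give a direct proof, since we need it for Lipschitz functions.

\begin{Proposition}\label{prop_pestov}
If $k\geq1$ and $u\in\Omega_k$ is reflection invariant, then
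\[
(2k+d)\norm{X_+u}^2=\norm{\nabla_xu}^2+(2k+d-4)\norm{X_-u}^2+\int_{\pl Q}\sum_a\kappa_a\norm{L_au}_{L^2(S^{d-1})}^2 .
\]
\end{Proposition}

\begin{proof}
View $u(x,\cdot\,)$ as a homogeneous harmonic polynomial on $\R^d$. We use the Fischer product $\ip{\cdot}{\cdot}_F$ on polynomials, for which multiplication by $v_j$ is adjoint to $\pl_{v_j}$. On $H_k$ its norm squared is $c_k=d(d+2)\cdots(d+2k-2)$ times the $L^2(S^{d-1})$ norm squared \cite[Chapter 5]{ABR}.

Put $Y_j=\pl_{v_j}u$, $\operatorname{div}Y=\sum_j\pl_{x_j}Y_j$ and $N=2k+d-2$. The polynomial $Xu=\sum_jv_j\pl_{x_j}u$ decomposes as $X_+u+|v|^2X_-u$. Applying the Laplacian in $v$ gives $\operatorname{div}Y=NX_-u$, and also
\[
|Xu|_F^2=|X_+u|_F^2+2N|X_-u|_F^2.
\]
On the other hand, the relation $[\pl_{v_i},v_j]=\delta_{ij}$ gives
\[
|Xu|_F^2=|\nabla_xu|_F^2+\sum_{i,j}\ip{\pl_{x_i}Y_j}{\pl_{x_j}Y_i}_F .
\]
The outer normal of $Q$ is $-n$. So for smooth $u$ the divergence theorem yields
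\begin{equation}\label{eq_reilly}
\int_Q\Big(\sum_{i,j}\ip{\pl_{x_i}Y_j}{\pl_{x_j}Y_i}_F-|\operatorname{div}Y|_F^2\Big)=\int_{\pl Q}\sum_a\ip{L_au}{\pl_{e_a}u}_F .
\end{equation}
Here the terms with normal derivatives have cancelled. Both sides are continuous quadratic forms on $H^1(Q)$, the right side through the trace in $H^{1/2}(\pl Q)$. Hence \eqref{eq_reilly} holds for Lipschitz $u$.

Let $q$ be a point at which $u|_{\pl Q}$ is differentiable. The polynomial $u(q,\cdot\,)$ is even under $R_q$, and $L_au$ is odd. When $q$ moves in the direction $e_a$, the normal rotates towards $e_a$ at rate $\kappa_a$. Differentiating the reflection invariance therefore shows that the odd part of $\pl_{e_a}u$ is $\kappa_aL_au$. So the boundary integrand equals $\sum_a\kappa_a|L_au|_F^2$, and
\[
\int_Q|X_+u|_F^2=\int_Q\big(|\nabla_xu|_F^2+N(N-2)|X_-u|_F^2\big)+\int_{\pl Q}\sum_a\kappa_a|L_au|_F^2 .
\]
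Divide by $c_k$ and use $c_{k+1}=(N+2)c_k$ and $c_k=Nc_{k-1}$.
\end{proof}

The first part of the corollary replaces the Beurling contraction of \cite[Lemma 4.4]{GPSU}. The second says that no conformal Killing tensor is compatible with the reflections.

\begin{Corollary}\label{cor_beurling}
Let $k\geq1$ and let $u\in\Omega_k$ be reflection invariant.
\begin{enumerate}
\item[(a)] We have $(2k+d-3)\norm{X_-u}^2\leq(2k+d-1)\norm{X_+u}^2$.
\item[(b)] If $X_+u=0$, then $u=0$.
\end{enumerate}
\end{Corollary}

\begin{proof}
For (a), use $\norm{\nabla_xu}^2\geq\norm{Xu}^2=\norm{X_+u}^2+\norm{X_-u}^2$. In (b), all terms on the right in Proposition \ref{prop_pestov} are nonnegative, so $u$ is independent of $x$. Every unit vector is a normal to $\pl Q$. Hence $u$ is invariant under all reflections of $S^{d-1}$, and so it is constant. As $k\geq1$, it vanishes.
\end{proof}

\section{Finite degree}\label{sec_degree}

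\begin{Theorem}\label{thm_degree}
Let $u\in\mc W$ be reflection invariant, and suppose that $Xu$ has degree $m$. Then $u$ has degree $\max\{m-1,0\}$. In particular $u$ is Lipschitz on $SQ$.
\end{Theorem}

\begin{proof}
Projection onto $H_k$ commutes with $\nabla_x$ and with orthogonal maps. So each $u_k$ belongs to $\Omega_k$ and is reflection invariant. The numbers $a_k=\norm{X_+u_k}^2$ satisfy
\[
\sum_ka_k\leq\sum_k\norm{\nabla_xu_k}^2=\norm{\nabla_xu}^2<\infty .
\]
For $k\geq m$ the component of degree $k+1$ of $Xu$ vanishes, so $X_+u_k=-X_-u_{k+2}$. Corollary \ref{cor_beurling}(a), applied to $u_{k+2}$, gives
\[
(2k+d-1)a_k\leq(2k+d+1)a_k\leq(2(k+2)+d-1)a_{k+2}.
\]
If $a_k>0$ for some $k\geq m$, then iterating gives $a_{k+2j}\geq c'/j$ for all $j\geq1$, with $c'>0$. This contradicts summability. Thus $X_+u_k=0$ for all $k\geq m$, and Corollary \ref{cor_beurling}(b) gives $u_k=0$ for $k\geq\max\{m,1\}$.
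\end{proof}

\section{Measurable solutions of the transport equation}\label{sec_measurable}

\noindent\ref{sec_measurable}.1. {\bf A closing lemma.}
A \emph{pseudo-orbit} is a sequence $(O_i,q_i,v_i^-,v_i^+)_{i\in\Z}$, periodic modulo $\Lambda$ with some period $N$. Here the $O_i$ are scatterers with $O_i\neq O_{i+1}$, $q_i\in\pl O_i$, and $v_i^\pm$ are unit vectors with
\[
v_i^+-v_i^-=\lambda_i\,n(q_i),\qquad\lambda_i>0 .
\]
Thus $\lambda_i=2\ip{v_i^+}{n(q_i)}\leq2$. Let $\sigma_i$ be the segment from $q_i$ to $q_{i+1}$, with length $\tau_i$ and direction $v_i$. Its \emph{defect} and its \emph{margin} are
\[
\eta_i=|v_i^+-v_i|+|v_{i+1}^--v_i|,\qquad
\mu_i=\min\Big\{\lambda_i,\ \lambda_{i+1},\ \min_{O\neq O_i,O_{i+1}}\dist(\sigma_i,O)\Big\}.
\]
Margins are defined in the same way for the flights of any regular trajectory. The point of the next lemma is that its constants do not deteriorate near grazing.

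\begin{Lemma}\label{lem_closing}
There are $\alpha,c_0>0$, depending only on $Q$, with the following property. Suppose that a pseudo-orbit satisfies $\mu_i>0$ and
\[
\eps_i:=\sum_{j\in\Z}\eta_je^{-\alpha|i-j|}\leq c_0\mu_i\qquad\text{for all }i.
\]
Then there is a regular periodic orbit $\gamma$, possibly traversed several times, such that
\[
\Big|\int_\gamma f-\sum_{i=1}^N\int_{\sigma_i}f\Big|\leq C\sum_{i=1}^N\eta_i .
\]
\end{Lemma}

\begin{proof}
Take $c_0<1/2$. Then $\sigma_i$ leaves $O_i$ and enters $O_{i+1}$ transversally. So $\sigma_i\subset\tQ$ and $10\rho\leq\tau_i\leq L$. Moreover $|v_i-v_{i-1}|\leq2\lambda_i$. By \eqref{eq_turn}, one of any $k_0$ consecutive indices has $\lambda_i\geq c$.

Minimize $\sum_{i=1}^N|q_{i+1}^*-q_i^*|$ over the sequences with $q_i^*$ in the solid body $O_i$ and with the same periodicity as $(q_i)$. Define $\sigma_i^*,\tau_i^*,v_i^*$ for a minimizer as before. Then $10\rho\leq\tau_i^*\leq C$, and minimality gives
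\begin{equation}\label{eq_kkt}
\ip{v_i^*-v_{i-1}^*}{q_i^*-q}\geq0\qquad\text{for all }q\in O_i .
\end{equation}

\smallskip
\noindent\emph{Step 1: an energy estimate.} Put $\delta q_i=q_i^*-q_i$ and $\delta v_i=v_i^*-v_i$. These are bounded. Define
\begin{gather*}
E_i=|\delta v_i|^2+\lambda_{i+1}|\delta q_{i+1}|^2,\qquad P_i=\ip{\delta v_i}{\delta q_i},\\
\theta_i=|\delta v_i|+|\delta q_i\wedge v_i|+|\delta q_{i+1}\wedge v_i| .
\end{gather*}
We claim that
\begin{equation}\label{eq_theta}
\theta_i^2\leq C\sum_{|j-i|\leq k_0+1}E_j .
\end{equation}
Indeed, at a nearby index $j$ with $\lambda_j\geq c$ we have $|\delta q_j|^2\leq CE_{j-1}$. We pass from $j$ to $i$ by means of
\[
|(\delta q_{l+1}-\delta q_l)\wedge v_l|\leq\tau_l^*|\delta v_l|,\qquad
|\delta q_l\wedge(v_l-v_{l-1})|\leq2\lambda_l|\delta q_l|\leq CE_{l-1}^{1/2}.
\]

For unit vectors $v,v'$ and any $y$ one has
\begin{equation}\label{eq_unit}
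|\ip{v'-v}{y}|\leq|v'-v|\,|y\wedge v|+\tfrac12|v'-v|^2|y| .
\end{equation}
In particular $|P_i|\leq C\theta_i^2$. Next,
\[
P_{i+1}-P_i=\ip{\delta v_i}{\delta q_{i+1}-\delta q_i}+\ip{\delta v_{i+1}-\delta v_i}{\delta q_{i+1}} .
\]
The first term equals $\frac12(\tau_i+\tau_i^*)|\delta v_i|^2$. In the second we substitute
\[
\delta v_{i+1}-\delta v_i=(v_{i+1}^*-v_i^*)-\lambda_{i+1}n(q_{i+1})+(v_{i+1}^+-v_{i+1})-(v_{i+1}^--v_i).
\]
We estimate the four resulting terms by \eqref{eq_kkt}, by \eqref{eq_convex}, and twice by \eqref{eq_unit}. This gives
\[
cE_i\leq P_{i+1}-P_i+C\big(\eta_i\theta_i+\eta_{i+1}\theta_{i+1}+\eta_i^2+\eta_{i+1}^2\big).
\]
Fix $l$, multiply by $\omega_i=e^{-2\alpha|i-l|}$ with $0<\alpha\leq1$, and sum over $\Z$. Summation by parts and $|\omega_i-\omega_{i-1}|\leq C\alpha\omega_i$ give
\[
c\sum\omega_iE_i\leq C\alpha\sum\omega_i\theta_i^2+C\sum\omega_i(\eta_i\theta_i+\eta_i^2).
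\]
By \eqref{eq_theta}, $\sum\omega_i\theta_i^2\leq C\sum\omega_iE_i$. For small $\alpha$, which we now fix, it follows that $\sum\omega_iE_i\leq C\sum\omega_i\eta_i^2$. Hence
\begin{equation}\label{eq_local}
\theta_l+E_l^{1/2}\leq C\eps_l\qquad\text{for all }l .
\end{equation}
The constant does not depend on $c_0$.

\smallskip
\noindent\emph{Step 2: the minimizer is a regular orbit.} If $c_0$ is small, \eqref{eq_local} gives
\[
|v_i^*-v_{i-1}^*|\geq\lambda_i-\eta_i-\eta_{i-1}-\theta_i-\theta_{i-1}>0 .
\]
By \eqref{eq_kkt}, $q_i^*$ then lies on $\pl O_i$, and $v_i^*-v_{i-1}^*$ is a positive multiple of $n(q_i^*)$. This is the law of reflection at a transversal collision. By convexity, $\sigma_i^*$ meets $O_i$ and $O_{i+1}$ only at its ends.

Let $y_i,y_i'$ be the orthogonal projections of $q_i^*,q_{i+1}^*$ to the line of $\sigma_i$. The segment $\sigma_i^*$ lies within $\theta_i$ of $[y_i,y_i']$. By convexity, $[y_i,q_i]$ lies within $\theta_i$ of $O_i$, and $[q_{i+1},y_i']$ lies within $\theta_i$ of $O_{i+1}$. So $\sigma_i^*$ lies within $2\theta_i$ of $O_i\cup\sigma_i\cup O_{i+1}$. For small $c_0$ we have $2\theta_i<\min\{\mu_i,10\rho\}$, and $\sigma_i^*$ meets no other scatterer. Thus the $\sigma_i^*$ form a regular periodic orbit $\gamma$.

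\smallskip
\noindent\emph{Step 3: comparison of the integrals.} The integral of $f$ over $\sigma_i^*$ differs by $O(\theta_i)$ from that of $f(\,\cdot\,,v_i)$ from $y_i$ to $y_i'$. Replacing $[y_i,y_i']$ by $\sigma_i$ for all $i$ produces, at the vertex $q_i$, the error
\[
\int_0^{\ip{\delta q_i}{v_{i-1}}}f(q_i+tv_{i-1},v_{i-1})\,dt-\int_0^{\ip{\delta q_i}{v_i}}f(q_i+tv_i,v_i)\,dt .
\]
This is $O(|v_i-v_{i-1}|\,|\delta q_i|)=O(E_{i-1}^{1/2})$. By \eqref{eq_local} the total error is at most $C\sum_{i=1}^N\eps_i\leq C\sum_{i=1}^N\eta_i$.
\end{proof}

\vspace{12pt}

\noindent\ref{sec_measurable}.2. {\bf Admissible jumps.}
Let $U=\{(x,v)\in SQ:\varrho(x)>\rho\}$. For $z\in U$ on a regular trajectory, number the flights of the trajectory so that $z$ lies on flight $0$. Let $\mu_j(z)$ be their margins, and put
\[
r(z)=\inf_{j\in\Z}e^{\alpha|j|}\mu_j(z)\in[0,2].
\]

\begin{Lemma}\label{lem_measure}
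The set $\{z\in U:r(z)<\eps\}$ has measure at most $C\eps$.
\end{Lemma}

\begin{proof}
Give the set of flights the measure $d\ell$, which is preserved by the map sending a flight to the next one. Flights have length at most $L$, so it suffices to estimate this measure. The flights with $\lambda<\eps$ at one end have measure $O(\eps^2)$. If a flight passes within $\eps<\rho$ of a third scatterer $O$, then its point closest to $O$ is not an endpoint. So its line satisfies $0<p<\eps$ for $O$, and such lines have measure $O(\eps)$. Only finitely many configurations of scatterers occur modulo $\Lambda$. Thus $\{\mu_0<\eps\}$ has measure $O(\eps)$. By invariance, $\{r<\eps\}$ has measure at most $\sum_jC\eps e^{-\alpha|j|}$.
\end{proof}

Let $G$ be the set of regular $z\in U$ with $r(z)>0$ for which there are times $T_n\to\infty$ with $\varphi_{T_n}z\to z$ and $r(\varphi_{T_n}z)\to r(z)$. It has full measure in $U$, by Lemma \ref{lem_measure} and Poincar\'e recurrence.

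Given $c_1>0$, call a pair of regular points $z,z'\in U$ \emph{admissible} if
\[
\dist(z,z')<c_1\min\{r(z),r(z')\}.
\]
A \emph{cycle} consists of points $z_1,\dots,z_J$ and times $t_1,\dots,t_J\in\R$ such that, with $z_j'=\varphi_{t_j}z_j$ and $z_{J+1}=z_1$, each pair $z_j',z_{j+1}$ is admissible. We write $h_j=\dist(z_j',z_{j+1})$.

\begin{Lemma}\label{lem_cycle}
Suppose that $If=0$. There are $c_1,C_1>0$ such that every cycle with all $z_j,z_j'\in G$ satisfies
\begin{equation}\label{eq_cycle}
\Big|\sum_j\int_0^{t_j}f(\varphi_tz_j)\,dt\Big|\leq C_1\sum_jh_j .
\end{equation}
\end{Lemma}

\begin{proof}
We first show the following: for each $r_0>0$ there is $T_0$ such that \eqref{eq_cycle} holds for all cycles, in $G$ or not, with $r(z_j),r(z_j')\geq r_0$ and $t_j\geq T_0$.

Lift the cycle to $\R^d$ and list the collisions along its pieces. Consider the jump from $z_j'=(x,v)$ to $z_{j+1}=(x',v')$. Let $q\in\pl O$ be the collision before $z_j'$ and $q'\in\pl O'$ the collision after $z_{j+1}$. We call $[q,q']$ a \emph{junction}. Since $|x-q|$ and $|q'-x'|$ exceed $\rho$, the junction has defect $O(h_j)$ and follows $[q,x]\cup[x',q']$ within $O(h_j)$. The integrals of $f$ over these two paths differ by $O(h_j)$. For small $c_1$ we have $O\neq O'$, since otherwise $[q,q']\subset O$, whereas $\varrho(x)>\rho$. So we obtain a pseudo-orbit whose only defects are at the junctions.

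The segment $[q,x]$ stays at distance at least $\rho$ from the scatterer which $z_j'$ hits next, by convexity of the distance to it. It stays at distance at least $\mu_0(z_j')$ from all the remaining scatterers other than $O$. The same applies to $[x',q']$. Hence, for small $c_1$, the junction has margin at least $c\min\{r(z_j'),r(z_{j+1})\}$.

If $T_0$ is large, consecutive junctions are at least $K$ flights apart, with $K$ large. Consider a flight $i$ of the $j$th piece, lying $a$ flights after one junction and $b$ flights before the next. Then
\begin{align*}
\mu_i&\geq\max\{r(z_j)e^{-\alpha a},\ r(z_j')e^{-\alpha b}\},\\
\eps_i&\leq C\big(h_{j-1}e^{-\alpha a}+h_je^{-\alpha b}\big)+Ce^{-\alpha K}e^{-\alpha\min\{a,b\}} .
\end{align*}
So $\eps_i\leq C(c_1+e^{-\alpha K}/r_0)\mu_i$. At a junction we have $\eps_i\leq Ch_j+Ce^{-\alpha K}$, and the same bound follows. Choose $c_1$ small, independently of $r_0$, and then $K$ large. Lemma \ref{lem_closing} and $If=0$ now give \eqref{eq_cycle}.

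Let $z\in G$, with return times $T_n$. Applying this special case to the cycle with $J=1$, $z_1=z$ and $t_1=T_n$, we get $\int_0^{T_n}f(\varphi_tz)\,dt\to0$. Finally, take any cycle in $G$, and add to each $t_j$ the $n$th return time of $z_j'$. For large $n$ this is again a cycle, and the special case applies to it. As $n\to\infty$, both sides of \eqref{eq_cycle} converge to their values for the original cycle.
\end{proof}

\begin{Proposition}\label{prop_measurable}
Suppose that $If=0$. There is a real measurable function $u$, defined on an invariant set of full measure containing $G$, such that
\begin{gather}
u(\varphi_tz)-u(z)=\int_0^tf(\varphi_{t'}z)\,dt'\qquad\text{for all }t,\label{eq_cocycle}\\
|u(z)-u(z')|\leq C_1\dist(z,z')\qquad\text{for admissible }z,z'\in G.\label{eq_lip}
\end{gather}
\end{Proposition}

\begin{proof}
A \emph{chain} is a finite sequence of moves between points of $G$, each of which is either a flow for some real time or an admissible jump. Its \emph{cost} is the sum of the signed integrals of $f$ along the flow moves, plus $C_1$ times the total length of the jumps. By Lemma \ref{lem_cycle}, closed chains have nonnegative cost.

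Being joined by a chain is an equivalence relation on $G$. The set $G$ is a countable union of measurable \emph{cells}, in each of which all pairs are admissible: intersect the sets $\{r>1/k\}$ with small balls. So there are countably many classes. Choose a base point in each class, and let $u(z)$ be the infimum of the costs of the chains from the base point to $z$. Closing these chains by one fixed chain from $z$ to the base point shows that $u(z)$ is finite.

Appending one move, in either direction, gives \eqref{eq_lip}. It also gives \eqref{eq_cocycle} whenever $z,\varphi_tz\in G$. The function $u$ is Lipschitz on each cell, hence measurable. Every flight spends an interval of time in $U$, so almost every trajectory meets $G$. We extend $u$ to those trajectories by \eqref{eq_cocycle}.
\end{proof}

\section{Regularity for solutions of the transport equation}\label{sec_regularity}

Let $u$ be given by Proposition \ref{prop_measurable}. We do not yet know that $u$ is integrable, so we fix $\beta\in(0,1]$ and work with
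\[
w=e^{i\beta u},\qquad(X-i\beta f)w=0 .
\]
We use three facts about a bounded function $W$ on a manifold; see \cite[Remark 3.25, Theorems 3.83 and 3.77]{AFP}.
\begin{enumerate}
\item[(i)] If $\norm{W(\cdot+h)-W}_{L^1}=O(|h|)$ locally in charts, then $W\in BV_{\rm loc}$, that is, $DW$ is a Radon measure.
\item[(ii)] In that case $DW=D^aW+D^sW$, where $D^sW$ is singular and the density of $D^aW$ is the approximate differential of $W$.
\item[(iii)] Such a $W$ has locally integrable traces on both sides of a smooth hypersurface $\Gamma$. The restriction of $DW$ to $\Gamma$ is the difference of the traces times the unit conormal times the area measure.
\end{enumerate}

\begin{Lemma}\label{lem_bv}
We have $w\in BV_{\rm loc}(U)$, and the density of $D^aw$ is bounded by $C_1\beta$.
\end{Lemma}

\begin{proof}
In a chart, \eqref{eq_lip} gives $|w(z+h)-w(z)|\leq C|h|$ for almost all $z$ such that $r(z)$ and $r(z+h)$ exceed $C|h|$. By Lemma \ref{lem_measure} the other $z$ form a set of measure $O(|h|)$, on which the difference is at most $2$. So (i) applies. Almost every point of $U$ is a density point of a cell, and $w$ is $C_1\beta$-Lipschitz on each cell. The bound now follows from (ii).
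\end{proof}

\vspace{12pt}

\noindent\ref{sec_regularity}.1. {\bf Passage through a grazing collision.}
The function
\[
\Phi(x,v)=\int_0^{\ip{x}{v}}f(x-tv,v)\,dt
\]
is smooth on $\R^d\times S^{d-1}$ and satisfies $X\Phi=f$. By \eqref{eq_cocycle}, $we^{-i\beta\Phi}$ is constant on almost every flight in $\tQ$.

Fix a scatterer $O$, and let $\mc N$ be the open set of lines meeting $\{\varrho_O<4\rho\}$. For $\ell\in\mc N$, let $W^-(\ell)$ and $W^+(\ell)$ be the values of $we^{-i\beta\Phi}$ on $\ell$ just after it enters this neighbourhood and just before it leaves it. These values are taken at points of $U$, so $W^\pm\in BV_{\rm loc}(\mc N)$ by Lemma \ref{lem_bv}. Almost everywhere we have
\begin{equation}\label{eq_match}
W^+=W^-\ \text{ on }\{p>0\},\qquad W^+\circ\mc R=e^{i\beta\psi}W^-\ \text{ on }\{p<0\}.
\end{equation}
Here $\psi(\ell)=\Phi(q,v)-\Phi(q,R_qv)$, where $q$ is the entry point of $\ell$. The function $\psi$ is smooth on $\{p<0\}$ and tends to $0$ at $\Gamma$.

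\begin{Lemma}\label{lem_graze}
The measures $DW^+$ and $DW^-$ have the same restriction to $\{p\geq0\}$.
\end{Lemma}

\begin{proof}
This is clear on $\{p>0\}$, and the traces on $\Gamma$ from that side agree. By (iii) it remains to compare the traces $T^\pm$ of $W^\pm$ from the side $p<0$. For $\zeta\in C_c(\mc N)$,
\[
\lim_{\eps\to0}\frac1\eps\int_{\{-\eps<p<0\}}W^\pm\zeta\,d\ell=\int_\Gamma T^\pm\zeta\,\frac{dS}{|dp|},
\]
where $dS$ is the area measure of a Riemannian metric with volume $d\ell$. In the integral of $W^+$ we change variables by $\mc R$, which preserves $d\ell$. By \eqref{eq_graze}, the new domain differs from $\{-\eps<p<0\}$ by a set of measure $o(\eps)$. On it, $\zeta\circ\mc R-\zeta$ and $\psi$ tend to zero uniformly. Since $|W^\pm|=1$, \eqref{eq_match} shows that the two integrals differ by $o(\eps)$. Hence $T^+=T^-$.
\end{proof}

\vspace{12pt}

\noindent\ref{sec_regularity}.2. {\bf Removal of the singular part.}
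We will use the function
\[
H(\xi,x)=\operatorname{sgn}B(\xi,x)\,|B(\xi,x)|^{1/2}.
\]
It is continuous, and $H(\lambda\xi,x)=|\lambda|H(\xi,x)$ for $\lambda\in\mathbb C$. So if a covector-valued measure is written as $\xi\sigma$ with $\sigma\geq0$, the signed measure $H(\xi,x)\sigma$ does not depend on this choice. It is also unchanged if $\xi$ is multiplied by a phase.

\begin{Proposition}\label{prop_singular}
On $\{\varrho>2\rho\}\times S^{d-1}$ the distribution $\nabla_xw$ is a function, and $|\nabla_xw|\leq C_1\beta$.
\end{Proposition}

\begin{proof}
In a flow box contained in $U$ we have $w=e^{i\beta\Phi}W(\ell)$ with $W\in BV_{\rm loc}$. Write $D^sW=\xi\sigma$. Then
\[
D^sw=e^{i\beta\Phi}\,\xi\,\sigma(d\ell)\,dt .
\]
If $\xi=(a,b)$ with respect to the base point $x$, then $a$ is the component in the $x$ variables and $b$ is the component in the $v$ variables. It follows that
\[
\nu=H(\xi,x)\,\sigma(d\ell)\,dt
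\]
is determined by $D^sw$, and so is a well defined signed Radon measure on $U$. By \eqref{eq_Bfree}, $t\mapsto H(\xi,x+tv)$ is absolutely continuous and nondecreasing. If $a\neq0$, its derivative is positive almost everywhere. Thus $X\nu$ is a nonnegative measure, and $a=0$ almost everywhere for $\sigma(d\ell)\,dt$ on any open set where $X\nu=0$.

Let $\chi_0$ be smooth and nondecreasing, zero on $(-\infty,2\rho]$, positive on $(2\rho,\infty)$, and equal to $1$ on $[3\rho,\infty)$. Then $\chi=\chi_0\circ\varrho$ is smooth with compact support in $U$, and
\begin{equation}\label{eq_flux}
0\leq\int\chi\,d(X\nu)=-\int X\chi\,d\nu .
\end{equation}
We show that $\int X\chi\,d\nu\geq0$.

This integral is a sum of contributions $F_O$, one for each scatterer $O$ modulo $\Lambda$. Write $D^sW^\pm=\xi^\pm\sigma^\pm$. If $p(\ell)\geq0$, let $x^-=x^+$ be the point of $\ell$ closest to $O$. If $p(\ell)<0$, let $x^-$ and $x^+$ be the points where $\ell$ enters and leaves $O$. Put $\chi^\pm(t)=\chi_0(\varrho_O(x^\pm+tv))$. Then
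\begin{align*}
F_O={}&\int_{\mc N}\int_{-\infty}^0(\chi^-)'(t)\,H(\xi^-,x^-+tv)\,dt\,d\sigma^-\\
&+\int_{\mc N}\int_0^\infty(\chi^+)'(t)\,H(\xi^+,x^++tv)\,dt\,d\sigma^+ .
\end{align*}
Only a compact subset of $\mc N$ contributes. By convexity of $\varrho_O$, we have $(\chi^-)'\leq0$ for $t<0$ and $(\chi^+)'\geq0$ for $t>0$. Also $\chi^\pm(0)=\chi_0(p)$, and $\chi^\pm(t)=1$ for large $|t|$. Since $H$ is nondecreasing in $t$,
\[
F_O\geq\int_{\mc N}(1-\chi_0(p))\,H(\xi^+,x^+)\,d\sigma^+-\int_{\mc N}(1-\chi_0(p))\,H(\xi^-,x^-)\,d\sigma^- .
\]
The parts of these integrals over $\{p\geq0\}$ cancel, by Lemma \ref{lem_graze}. On the open set $\{p<0\}$ the weight is $1$. There \eqref{eq_match} shows that the measure preserving diffeomorphism $\mc R$ carries $D^sW^-$ to $D^sW^+$, up to a phase. The entry point of $\ell$ is the exit point of $\mc R\ell$, so \eqref{eq_Brefl} shows that the first integral is at least the second. Hence $F_O\geq0$.

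By \eqref{eq_flux}, $X\nu=0$ where $\chi>0$. So the $x$-component of $D^sw$ vanishes there, and the bound follows from Lemma \ref{lem_bv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_livsic}]
Apply Proposition \ref{prop_singular} with $\beta=1/k$. For almost every $v$, the functions $(e^{i\beta u(\cdot,v)}-1)/(i\beta)$ agree almost everywhere on $\{\varrho>2\rho\}$ with locally $C_1$-Lipschitz functions. They converge pointwise to $u(\cdot,v)$ as $k\to\infty$, so $u(\cdot,v)$ has the same property.

Suppose now that $0<\varrho_O(x)\leq2\rho$. Along one of the two rays $x\pm tv$, $t\geq0$, the convex function $\varrho_O$ is nondecreasing. It reaches the value $3\rho$ in bounded time, with no collision on the way. By \eqref{eq_cocycle}, $u(\cdot,v)$ is therefore $C$-Lipschitz near $x$ as well. So for almost every $v$ the function $u(\cdot,v)$ has a $C$-Lipschitz representative on $Q$. Its boundary values are almost everywhere the limits of $u$ along flights. Hence \eqref{eq_cocycle} gives both $Xu=f$ and reflection invariance.

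It remains to see that $u$ is bounded. If $\bar u(v)$ is the mean of $u(\cdot,v)$, then $|u-\bar u|\leq C$. Hence $|\bar u(v)-\bar u(R_qv)|\leq C$ for almost every $(q,v)\in\pl O\times S^{d-1}$. The Gauss map of $\pl O$ is a diffeomorphism, and any $v'\neq v$ is the reflection of $v$ in the hyperplane $(v-v')^\perp$. So $|\bar u(v)-\bar u(v')|\leq C$ for almost every pair $(v,v')$. Thus $u\in\mc W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_xray}]
If $If=0$, combine Theorems \ref{thm_livsic} and \ref{thm_degree}. Conversely, suppose that $f=Xu$ with $u$ Lipschitz and reflection invariant. By continuity, the integral of $f$ over each flight is the difference of the values of $u$ at its ends. These differences add up to zero along a periodic orbit.
\end{proof}

\section{Isospectral deformations}\label{sec_deformations}

\begin{proof}[Proof of Theorem \ref{thm_rigidity}]
A regular periodic orbit is a critical point of the length $\sum_i|q_{i+1}-q_i|$ on $\prod_i\pl O_i$. In the notation of Section \ref{sec_measurable}, the Hessian at this point is
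\[
\sum_i\tau_i^{-1}|(\delta q_{i+1}-\delta q_i)\wedge v_i|^2+\sum_i\lambda_i\,\mathrm{II}_{q_i}(\delta q_i,\delta q_i),
\]
which is positive definite. It follows that $\mc L(Q_0)$ is countable. It also follows that each regular periodic orbit of $Q_s$ continues smoothly, as a regular periodic orbit, to nearby values of the parameter. Its length is a continuous function with values in $\mc L(Q_0)$, and so it is locally constant.

Fix $s$, and let $Y=(\pl_s\Psi_s)\circ\Psi_s^{-1}$ and $S_s=(\pl_sA_s)A_s^{-1}$. Then $Y(x+k)=Y(x)+S_sk$ for $k\in A_s\Lambda$. So
\[
f(x,v)=\ip{DY(x)v}{v}
\]
is a smooth function of degree $2$ on $SQ_s$. The velocity of a vertex $q_i$ of a periodic orbit is $Y(q_i)$ plus a vector tangent to $\pl O_i$. By the law of reflection, the tangent vectors do not contribute to the derivative of the length. This derivative is therefore
\[
\sum_i\ip{v_i}{Y(q_{i+1})-Y(q_i)}=\int_\gamma f .
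\]
Hence $If=0$.

By Theorem \ref{thm_xray}, $f=Xu$ with $u=u_0(x)+\ip{V(x)}{v}$, where $V$ is a periodic Lipschitz vector field on $\tQ_s$. Reflection invariance means that $V$ is tangent to the boundary. The part of the equation which is even in $v$ reads $\ip{D(Y-V)v}{v}=0$. So $Y-V$ is a Killing field on the connected set $\tQ_s$, that is, an affine vector field with skew-symmetric linear part. Since $V$ is periodic, this linear part is $S_s$. Thus $S_s$ is skew-symmetric, and for some $b_s\in\R^d$
\begin{equation}\label{eq_normal}
\ip{Y(q)}{n(q)}=\ip{S_sq+b_s}{n(q)},\qquad q\in\pl\tQ_s .
\end{equation}

Multiply \eqref{eq_normal} by $n$ and integrate over the boundary of one scatterer. This gives an invertible linear system for $b_s$, which shows that $b_s$ is smooth in $s$. Let $g_s$ be the flow of the time dependent vector field $S_sx+b_s$, with $g_0=\mathrm{Id}$. Each $g_s$ is an isometry with linear part $A_s$. By \eqref{eq_normal}, the boundary of $g_s^{-1}(\tQ_s)$ has zero normal velocity. So $g_s^{-1}(\tQ_s)=\tQ_0$ for all $s$.
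\end{proof}

\end{document}
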